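\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\lust}{\operatorname{l.u.st}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\rem}{\medskip\noindent{\bf Remark\ \ }}

\title{Nonseparable homogeneous Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every cardinal $\kappa$ of uncountable cofinality we construct a
reflexive Banach space with a symmetric basis of cardinality $\kappa$
which is isomorphic to each of its closed subspaces of density
$\kappa$, but not to a Hilbert space. Thus the nonseparable version of
Banach's homogeneous space problem has a negative answer. If $\kappa$
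has countable cofinality, no such space with a symmetric basis exists.
\end{abstract}

\section{Introduction}

The aim of this paper is to show that the solution of the homogeneous
space problem does not extend to nonseparable spaces. For an infinite
cardinal $\kappa$, call a Banach space \emph{$\kappa$-homogeneous} if it
has density $\kappa$ and is isomorphic to each of its closed
infinite-dimensional subspaces of density $\kappa$. The Hilbert space
$l_2(\kappa)$ is an example, and Banach [B] asked whether it is the only
one when $\kappa=\aleph_0$. The answer is yes, by theorems of
R.~Komorowski and N.~Tomczak-Jaegermann [K-T.1] and W.~T.~Gowers [G].
For uncountable $\kappa$ the same question has, to our knowledge,
remained open. We answer it in the negative, in ZFC, whenever $\kappa$
has uncountable cofinality. In particular, there is a reflexive
non-Hilbertian space of density $\aleph_1$ which is isomorphic to all its
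nonseparable closed subspaces.

The examples have symmetric bases, and in this class the condition on
$\kappa$ is exact: a $\kappa$-homogeneous space with a symmetric basis is
Hilbertian if $\kappa$ has countable cofinality. We do not know whether
symmetry can be omitted from the last statement for uncountable $\kappa$.

Most of the work goes into finding a symmetric norm for which every
subspace is isomorphic to a complemented subspace. The closest earlier
results are those of W.~B.~Johnson and A.~Szankowski [J-S], who continued
the study of spaces very close to Hilbert space begun in [J]. They found
non-Hilbertian spaces with a symmetric basis all of whose subspaces have
the approximation property. They also found a separable non-Hilbertian
space in which every subspace is isomorphic to a complemented subspace.
The latter is asymptotically Hilbertian, and no space of that kind can
serve here, since a nonseparable asymptotically Hilbertian space contains
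a Hilbert space of the same density.

Our method has some resemblance to that of [K-T.1]. There one works with an
ordered sequence of partitions, each much coarser than the one before,
and with vectors whose norm is Euclidean inside a cell but not across
cells. This allows an operator to be analysed one scale at a time. In
[K-T.1] the scales are used to exclude operators on a specially built
subspace. We use scales to build operators on an arbitrary subspace. Such a
subspace respects no partition, so we work
with matrices whose columns are bounded in $l_1$. Partitions themselves
appear in Lemma~\ref{blocks} and in Theorem~\ref{countable}, which rests
on the sequel [K-T.2].

Three classical devices are adapted. Our local approximation of
operators is in the spirit of Kaplansky's density theorem. Consecutive
scales are linked by a discrete Riccati equation, which yields a Hardy
inequality in the traditional way. The embedding is modelled on
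Calder\'on's reproducing formula with a vanishing moment.

Section~2 contains the local approximation and the definition of the
space. The complemented embeddings are constructed in Section~3.
Homogeneity is deduced in Section~4 by Pe\l czy\'nski's decomposition
method [P]. Section~5 treats quotients and countable cofinality.

\section{Notation and preliminaries}

Our terminology is that of [L-T]. Subspaces are closed and scalars are
real. Sections 2--4 remain valid over the complex field if real parts are
inserted in the inequalities. We write $a\lesssim b$ if $a\le Cb$ for an
absolute constant $C$. A basis indexed by an arbitrary set is
\emph{$1$-symmetric} if the norm is invariant under permutations and
changes of signs, and \emph{symmetric} if this holds for an equivalent
norm.

For a vector $x$ on a set $I$, its norms in $l_2(I)$, $l_1(I)$ and
$l_\infty(I)$ are denoted by $|x|$, $\|x\|_1$ and $\|x\|_\infty$. For an
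operator $S:l_2(I)\to l_2(J)$ we write $|S|$ for its norm and
$\|S\|_1=\sup_i\|Se_i\|_1$ for its norm from $l_1(I)$ to $l_1(J)$.
For $0<\la\le1$ and $x\in l_2(I)$ put
$$
K(\la,x)=\inf\{|u|+\la\|v\|_1 : x=u+v\}.
$$
This is a $1$-symmetric norm, with $\la|x|\le K(\la,x)\le|x|$. If $x=u+v$,
then $|x|^2\le|x|\,|u|+\|x\|_\infty\|v\|_1$. Hence
\begin{equation}\label{flat}
|x|\le\max\{K(\la,x),\ \|x\|_\infty/\la\}.
\end{equation}
Suppose that $G$ is self-adjoint, $|G|\le1$, and
$\ip{Gv}{v}\le\la^2\|v\|_1^2$ for all $v\in l_1(I)$. The identity
$\ip{Gx}{x}=\ip{Gv}{v}+2\ip{Gx}{u}-\ip{Gu}{u}$ then gives
\begin{equation}\label{form}
\ip{Gx}{x}\le2|Gx|\,K(\la,x)+K(\la,x)^2\qquad\mbox{for } x\in l_2(I).
\end{equation}
We also need the following elementary inequality for $c_t\ge0$, which
follows from the Cauchy--Schwarz inequality:
\begin{equation}\label{hardy}
\sum_{l\ge0}2^l\Bigl(\sum_{t\ge l}c_t\Bigr)^2\lesssim\sum_{t\ge0}2^tc_t^2 .
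\end{equation}

The next proposition is our substitute for taking the block diagonal part
of a positive operator. Its constant depends neither on the operator nor
on the index set.

\begin{prop}\label{local}
For every $\ep>0$ there is $R(\ep)\ge1$ with the following property. If
$h$ is an operator on some $l_2(I)$ with $0\le h\le1/2$, then there is a
self-adjoint operator $\sigma$ such that, with $\theta=\sigma^2$,
\begin{description}
\item[(i)] $\theta\le1/2$ and $\|\sigma\|_1\le R(\ep)$;
\item[(ii)] $|\ip{(\theta-h)v}{v}|\le\ep\|v\|_1^2$ for all $v\in l_1(I)$;
\item[(iii)] $\ip{(\theta-h)v}{\theta v}\le\ep\|v\|_1^2$ for all
$v\in l_1(I)$.
\end{description}
\end{prop}

We first prove a version in which the inequalities hold on average. Given
$h$, put
$$
\phi_1(\theta,v)=-\phi_2(\theta,v)=\ip{(\theta-h)v}{v},\qquad
\phi_3(\theta,v)=\ip{(\theta-h)v}{\theta v}.
$$
Let ${\cal C}_R$ be the set of operators $\theta$ on $l_2(I)$ with
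$0\le\theta\le1/2$ and $\|\theta\|_1\le R$.

\begin{lemma}\label{average}
For every $\ep>0$ there is $R$ such that the following holds for all $I$
and $h$ as above. If $\mu$ is a probability on a finite set $\Omega$ and
$w^1,w^2,w^3$ map $\Omega$ into the unit ball of $l_1(I)$, then some
$\theta\in{\cal C}_R$ satisfies
$$
\sum_{j=1}^3\int\phi_j(\theta,w^j(\omega))\,d\mu(\omega)<\ep .
$$
\end{lemma}

\begin{proof}
Suppose that for each $n$ the data $I_n,h_n,\mu_n,w_n^j$ form a
counterexample with $R=n$. Let $H$ be the ultraproduct of the Hilbert
spaces $L_2(\mu_n;l_2(I_n))$ along a free ultrafilter. A bounded sequence
of operators on the spaces $l_2(I_n)$ acts on $H$, and we write $h$ for
the operator given by $(h_n)$. Let $\cal D$ consist of the elements of
$H$ which have a representative $(w_n)$ with
$\sup_{n,\omega}\|w_n(\omega)\|_1<\infty$. Let $H_0$ be the closure of
$\cal D$, and let $a$ be the compression of $h$ to $H_0$. Then
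$0\le a\le1/2$.

For $\tau>0$, obtain $h_n^\tau$ from the matrix of $h_n$ by deleting all
entries of modulus at most $\tau$. This matrix is symmetric and
$\|h_n^\tau\|_1\le1/\tau$, so $|h_n^\tau|\le1/\tau$ by Schur's test. The
resulting self-adjoint operator $h^\tau$ on $H$ leaves $\cal D$ and $H_0$
invariant. We claim that
\begin{equation}\label{core}
\lim_{\tau\to0}h^\tau w=aw\qquad\mbox{for } w\in{\cal D}.
\end{equation}
Let $\|w_n(\omega)\|_1\le c$, and put
$$
m(\tau)=\lim_n\int\sum_i|w_n(\omega)(i)|\,|h_n^\tau e_i|^2\,d\mu_n(\omega).
$$
The function $m$ is monotone and bounded by $c$. For $\tau'<\tau$ the
vectors $h_n^\tau e_i$ and $(h_n^{\tau'}-h_n^\tau)e_i$ have disjoint
supports, so the Cauchy--Schwarz inequality gives
$$
\|h^{\tau'}w-h^\tau w\|_H^2\le c\,(m(\tau')-m(\tau)).
$$
Thus $h^\tau w$ converges in $H_0$. The entries of $h_n-h_n^\tau$ have
modulus at most $\tau$, so $\ip{(h-h^\tau)w}{w'}\to0$ for every
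$w'\in\cal D$. This identifies the limit and proves (\ref{core}).

Recall that if self-adjoint operators converge pointwise on a common core
to a self-adjoint operator, then any bounded continuous function of them
converges strongly to the same function of the limit ([R-S], Theorems
VIII.25(a) and VIII.20(b); in the real case, complexify). Take
$f(s)=\min(\max(s,0),1/2)$. Then $f(h^\tau)\to f(a)=a$ strongly on $H_0$.
Also, $f$ is a uniform limit on $[-1/\tau,1/\tau]$ of polynomials which
map this interval into $[0,1/2]$. We can therefore fix $\tau$ and such a
polynomial $g$ so that $\theta=g(h^\tau)$ satisfies
$\|\theta w^j-aw^j\|_H<\ep/3$ for $j=1,2,3$.

The operators $\theta_n=g(h_n^\tau)$ belong to ${\cal C}_n$ for large $n$.
By the choice of the counterexamples,
$$
\ip{(\theta-h)w^1}{w^1}-\ip{(\theta-h)w^2}{w^2}
+\ip{(\theta-h)w^3}{\theta w^3}\ge\ep .
$$
The vectors $w^j$ and $\theta w^3$ lie in the unit ball of $H_0$. Hence
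$h$ may be replaced by $a$ in this expression, which is then smaller than
$\ep$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
Take $R$ from Lemma~\ref{average} for $\ep/2$. The set ${\cal C}_R$ is
convex and compact in the weak operator topology, and the functions
$\phi_j(\cdot,v)$ are convex and lower semicontinuous on it. We claim
that some $\theta_0\in{\cal C}_R$ satisfies $\phi_j(\theta_0,v)\le\ep/2$
for all $j$ and all $\|v\|_1\le1$.

Otherwise finitely many of these conditions, given by
$(j_\omega,v_\omega)_{\omega\in\Omega}$, are already incompatible. The
convex set
$$
\{s\in\mathbb R^\Omega:\ \mbox{there is }\theta\in{\cal C}_R\mbox{ with }
s_\omega\ge\phi_{j_\omega}(\theta,v_\omega)\mbox{ for all }\omega\}
$$
is then disjoint from $\{s:\max_\omega s_\omega<\ep/2\}$. Separating the
two sets, we get a probability $\mu$ on $\Omega$ such that
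$\int\phi_{j_\omega}(\theta,v_\omega)\,d\mu\ge\ep/2$ for all
$\theta\in{\cal C}_R$. This contradicts the lemma, applied with
$w^j(\omega)=v_\omega$ if $j_\omega=j$ and $w^j(\omega)=0$ otherwise.

Finally, choose a polynomial $g$ with $g(s)^2\le1/2$ and
$|g(s)^2-s|\le\ep/3$ on $[0,1/2]$, and put $\sigma=g(\theta_0)$. Passing
from $\theta_0$ to $\sigma^2$ changes each $\phi_j$ by at most $\ep/2$ on
the unit ball of $l_1(I)$. The number $\|\sigma\|_1$ is bounded in terms
of $g$ and $R$, which depend only on $\ep$.
\end{proof}

We now fix the scales. Put $\la_0=1$. If $\la_0,\ldots,\la_l$ have been
chosen, let
$$
R_s=R(\la_s^2/3)\quad(1\le s\le l),\qquad
M_l=10(l+1)\prod_{s=1}^l(3R_s^3),
$$
and let $\la_{l+1}$ be the reciprocal of an integer with
$\la_{l+1}\le\la_l^2/M_l$. Write $K_l(x)=K(\la_l,x)$, so that
$K_0(x)=|x|$. For $l\ge1$ and $c\ge1$ the definition of $K$ gives
\begin{equation}\label{interp}
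K_l(Sx)\le c\,K_{l-1}(x)\qquad\mbox{if } |S|\le c\mbox{ and }
\|S\|_1\le M_{l-1}/\la_{l-1}.
\end{equation}

For any set $I$, let $X(I)$ be the space of all $x\in l_2(I)$ for which
\begin{equation}\label{norm}
\|x\|=\Bigl(\sum_{l\ge0}2^lK_l(x)^2\Bigr)^{1/2}<\infty .
\end{equation}
The unit vectors belong to $X(I)$ because $\sum2^l\la_l^2<\infty$. By
dominated convergence they form a $1$-symmetric basis. The space $X(I)$
is the diagonal of an $l_2$-sum of spaces isomorphic to $l_2(I)$, so it
is reflexive. By (\ref{flat}),
\begin{equation}\label{flat2}
|x|\le\max\{2^{-l/2}\|x\|,\ \|x\|_\infty/\la_l\}\qquad\mbox{for all } l.
\end{equation}
In particular, $n^{-1/2}\|e_1+\cdots+e_n\|\to\infty$. A normalized
unconditional basis of a Hilbert space is equivalent to an orthonormal
one, so $X(I)$ is not Hilbertian when $I$ is infinite.

\section{General construction of complemented embeddings}

The spaces just defined contain complemented copies of all their
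subspaces, with uniform constants.

\begin{thm}\label{retract}
Let $I$ be an infinite set and let $Y$ be a subspace of $X(I)$. There are
operators $A:Y\to X(I)$ and $B:X(I)\to Y$ such that $BA$ is the identity
of $Y$ and $\|A\|,\|B\|\lesssim1$.
\end{thm}

We shall split a vector of $Y$ into pieces, one for each scale, and store
the $t$-th piece on cells of size $\la_t^{-2}$. The following space
records the cost of doing so. Write a vector on $\{0,1,\ldots\}\times I$
as $z=(z_t)_{t\ge0}$, where $z_t$ is a vector on $I$. Let $Z(I)$ be the
space with the norm
$$
\|z\|_Z=\Bigl(\|z\|^2+\sum_{t\ge0}2^t|z_t|^2\Bigr)^{1/2}.
$$

\begin{lemma}\label{blocks}
Let $\widehat I=\{(t,i,j):t\ge0,\ i\in I,\ 1\le j\le\la_t^{-2}\}$ and put
$(Wz)(t,i,j)=\la_tz_t(i)$. Then $W$ is an isometry for the Euclidean
norms, and
$$
\|Wz\|\lesssim\|z\|_Z,\qquad\|W^*x\|_Z\lesssim\|x\| .
$$
\end{lemma}

\begin{proof}
The first assertion is clear. On the components with $t<l$ the
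$l_1$-norm of $W$ is at most $1/\la_{l-1}$. So (\ref{interp}) gives
$$
K_l(Wz)\le K_{l-1}(z)+\Bigl(\sum_{t\ge l}|z_t|^2\Bigr)^{1/2}
\qquad\mbox{for } l\ge1,
$$
and the first estimate follows by summation. The operator $W^*$ is a
contraction in both $l_1$ and $l_2$, so $\|W^*x\|\le\|x\|$. Moreover,
$|(W^*v)_t|\le\la_t\|v\|_1$, whence $|(W^*x)_t|\le K_t(x)$. This proves
the second estimate.
\end{proof}

The main step is the finite-dimensional case.

\begin{prop}\label{finite}
Let $F$ be a finite-dimensional subspace of $X(I)$. There are operators
$A:F\to Z(I)$ and $B:Z(I)\to F$ such that $BA$ is the identity of $F$,
$\|A\|,\|B\|\lesssim1$, and $|Bz|\le|z|$ for all $z$.
\end{prop}

\begin{proof}
Choose $L\ge2$ such that
\begin{equation}\label{trunc}
\|y\|^2\le2\sum_{l=0}^L2^lK_l(y)^2\qquad\mbox{for } y\in F.
\end{equation}
Let $p$ be the orthogonal projection of $l_2(I)$ onto $F$, and put
$\theta_L=(1-p)/2$. For $t=L-1,\ldots,1$, in this order, let
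\begin{equation}\label{riccati}
h_t=2\theta_{t+1}(1-\theta_{t+1}).
\end{equation}
Then $0\le h_t\le1/2$. Let $\sigma_t$ and $\theta_t=\sigma_t^2$ be given
by Proposition~\ref{local} for $h_t$ and $\ep=\la_t^2/3$. Thus
$\|\sigma_t\|_1\le R_t$. Put $\sigma_0=1$ and
$$
k_t=1-\theta_t,\qquad k_t'=1-2\theta_t\qquad(1\le t\le L).
$$
These are positive contractions. For $1\le t<L$ their $l_1$-norms are at
most $3R_t^2$, and
\begin{equation}\label{bessel}
|\sigma_tx|^2+|k_tx|^2\le|x|^2,\qquad|\sigma_tx|^2+|k_t'x|^2\le|x|^2 .
\end{equation}
Finally, let
$$
a_t=k_tk_{t+1}\cdots k_{L-1},\qquad a_t'=k_t'k_{t+1}'\cdots k_{L-1}',
\qquad a_L=a_L'=1 .
$$

\medskip\noindent\emph{Step 1. Definition of $A$ and $B$.}
For $z\in Z(I)$ put $x_0=z_0$ and
$$
x_t=k_tx_{t-1}+\sigma_tz_t\qquad(1\le t<L),
$$
and define
$$
Bz=px_{L-1}=p\sum_{t=0}^{L-1}a_{t+1}^*\sigma_tz_t .
$$
By (\ref{bessel}), the adjoint of the map $z\mapsto x_t$ is a contraction
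for the Euclidean norms. The map itself has $l_1$-norm at most $M_t$.
Hence $|Bz|\le|z|$, and by (\ref{interp}),
\begin{equation}\label{xt}
K_t(x_{t-1})\le K_{t-1}(z)\qquad(1\le t\le L).
\end{equation}

Put $P_0=3$, $P_0'=-2$ and, for $1\le t<L$,
$$
P_t=3(2-\theta_t),\qquad P_t'=-2(3-2\theta_t).
$$
Define $Ay=(A_0y,\ldots,A_{L-1}y,0,0,\ldots)$, where
$$
A_t=\sigma_t\,(P_ta_{t+1}+P_t'a_{t+1}').
$$
For $1\le t<L$ we have $\theta_tP_t=3(1-k_t^2)$ and
$\theta_tP_t'=-2(1-k_tk_t')$. Therefore
$$
a_{t+1}^*\sigma_tA_t=3(a_{t+1}^*a_{t+1}-a_t^*a_t)
-2(a_{t+1}^*a_{t+1}'-a_t^*a_t').
$$
Summing over $t$ and adding $a_1^*A_0=3a_1^*a_1-2a_1^*a_1'$, we get
$\sum_{t<L}a_{t+1}^*\sigma_tA_t=1$. Thus $BAy=y$ for $y\in F$. The reason
for using two products is the cancellation
\begin{equation}\label{cancel}
P_t+P_t'=\theta_t\qquad(1\le t<L).
\end{equation}

\medskip\noindent\emph{Step 2. A Hardy inequality on $F$.}
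Fix $y\in F$ and put $\delta_t=|\theta_ty|$ for $1\le t\le L$. Note that
$\theta_Ly=0$. We claim that
\begin{equation}\label{key}
\sum_{t=1}^L2^t\delta_t^2\lesssim\|y\|^2 .
\end{equation}
Let $Q_t=2^t\ip{\theta_ty}{y}$. By (\ref{riccati}), for $1\le t<L$,
$$
2^{t+1}\delta_{t+1}^2=Q_{t+1}-Q_t+2^t\ip{(\theta_t-h_t)y}{y}.
$$
We have $Q_L=0$, $Q_1\ge2\delta_1^2$ and $|h_ty|\le2\delta_{t+1}$. By
Proposition~\ref{local}(ii), inequality (\ref{form}) applies to
$\theta_t-h_t$ with $\la=\la_t$. Summation gives
$$
\sum_{t=1}^L2^t\delta_t^2\le\sum_{t=1}^{L-1}2^t
\bigl(2(\delta_t+2\delta_{t+1})K_t(y)+K_t(y)^2\bigr).
$$
Now (\ref{key}) follows from the Cauchy--Schwarz inequality.

\medskip\noindent\emph{Step 3. The norm of $A$.}
For $t\ge1$ put $\eta_t=\sum_{t\le s\le L}\delta_s$, so that $\eta_t=0$
for $t\ge L$. By (\ref{hardy}) and (\ref{key}) we have
$\sum2^t\eta_t^2\lesssim\|y\|^2$. Since
$$
a_t-1=-\sum_{s=t}^{L-1}k_t\cdots k_{s-1}\theta_s ,
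$$
and similarly for $a_t'$, we get
\begin{equation}\label{near}
|a_ty-y|\le\eta_t,\qquad|a_t'y-y|\le2\eta_t\qquad(1\le t\le L).
\end{equation}
As $|P_t|,|P_t'|\le6$, relations (\ref{cancel}) and (\ref{near}) show
that $|A_ty|\le18\eta_t$ for $1\le t<L$. Also $|A_0y|\le5|y|$. Hence
\begin{equation}\label{weights}
\sum_t2^t|A_ty|^2\lesssim\|y\|^2 .
\end{equation}

Next fix $l\ge1$ and let $m=\min(l,L)$. The part of $Ay$ with $t<m$
equals $Ua_my+U'a_m'y$, where
$$
Ux=(\sigma_tP_tk_{t+1}\cdots k_{m-1}x)_{t<m},\qquad
U'x=(\sigma_tP_t'k_{t+1}'\cdots k_{m-1}'x)_{t<m}.
$$
Since $P_t$ and $P_t'$ commute with $\sigma_t$, (\ref{bessel}) gives
$|U|,|U'|\le6$. The $l_1$-norms of $U$ and $U'$ are at most
$M_{m-1}\le M_{l-1}$. By (\ref{interp}) and (\ref{near}),
$$
K_l(Ay)\le12K_{l-1}(y)+18\eta_l
+\Bigl(\sum_{t\ge l}|A_ty|^2\Bigr)^{1/2}.
$$
Together with (\ref{weights}), this yields $\|Ay\|_Z\lesssim\|y\|$.

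\medskip\noindent\emph{Step 4. The norm of $B$.}
Fix $z\in Z(I)$. For $1\le t\le L$ put
$$
d_t=|\theta_tx_{t-1}|,\qquad b_t=|z_t|+K_{t-1}(z),\qquad
E_t=2^t\ip{\theta_tk_tx_{t-1}}{x_{t-1}}.
$$
Clearly $\sum2^tb_t^2\lesssim\|z\|_Z^2$. We claim that
\begin{equation}\label{energy}
E_{t+1}-E_t+2^{t-1}d_t^2\le6\cdot2^t(d_t+d_{t+1}+b_t)\,b_t
\qquad(1\le t<L).
\end{equation}
To prove this, write $x,h,\theta,k$ for $x_{t-1},h_t,\theta_t,k_t$. By
(\ref{riccati}) we have $E_{t+1}=2^t\ip{hx_t}{x_t}$ and
$|hx_t|\le2d_{t+1}$. Since $kx=x_t-\sigma_tz_t$ and $h\ge0$,
\begin{equation}\label{e1}
\ip{hx_t}{x_t}\le\ip{hkx}{kx}+4d_{t+1}|z_t| .
\end{equation}
Consider the self-adjoint operator
$$
G=(h-\theta)+\theta(\theta-h)+(\theta-h)\theta .
$$
Since $h\le1/2$,
\begin{equation}\label{e2}
khk=G+\theta-2\theta^2+\theta h\theta\le G+\theta k-\theta^2/2 .
\end{equation}
We have $|G|\le1$. Parts (ii) and (iii) of Proposition~\ref{local} give
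$\ip{Gv}{v}\le\la_t^2\|v\|_1^2$ for $v\in l_1(I)$. Furthermore,
$|x_t-x|\le d_t+|z_t|$, so
$$
|hx|\le2d_{t+1}+\tfrac12(d_t+|z_t|),\qquad
|Gx|\le\tfrac32|hx|+2d_t\le3(d_t+d_{t+1})+|z_t| .
$$
By (\ref{form}) and (\ref{xt}),
$$
\ip{Gx}{x}\le\bigl(6(d_t+d_{t+1})+2|z_t|\bigr)K_{t-1}(z)+K_{t-1}(z)^2 .
$$
Combining this with (\ref{e1}) and (\ref{e2}), we obtain (\ref{energy}).

Let $D^2=\sum_{t=1}^L2^td_t^2$. We have $E_1\le|z_0|^2$, and
$E_L\ge2^Ld_L^2$ because $\theta_Lk_L\ge\theta_L^2$. Summing
(\ref{energy}) gives $D^2\lesssim(D+\|z\|_Z)\|z\|_Z$, and hence
$D\lesssim\|z\|_Z$.

Finally, $|x_{L-1}-Bz|=2d_L$. So for $1\le l\le L$ it follows from
(\ref{xt}) that
$$
K_l(Bz)\le K_l(x_{l-1})+|Bz-x_{l-1}|
\le K_{l-1}(z)+2\sum_{t=l}^L(d_t+|z_t|).
$$
Also $K_0(Bz)\le|z|$. Since $Bz\in F$, inequalities (\ref{trunc}) and
(\ref{hardy}) give $\|Bz\|\lesssim\|z\|_Z$.
\end{proof}

It remains to pass to the limit. Weak limits do not respect products of
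operators, so we also take an ultrapower of the index set.

\begin{proof}[Proof of Theorem~\ref{retract}]
Apply Proposition~\ref{finite} and compose with $W$ and $W^*$. For every
finite-dimensional $F\subset Y$ we obtain operators
$A_F:F\to X(\widehat I)$ and $B_F:X(\widehat I)\to F$. Their norms are at
most an absolute constant $C$, the product $B_FA_F$ is the identity, and
$|B_Fx|\le|x|$.

Let $\cal U$ be an ultrafilter on the set of these subspaces $F$ which
refines the order filter. Let $J$ be the set-theoretic ultrapower of
$\widehat I$ along $\cal U$, and represent each $j\in J$ by a family
$(j_F)$. Finitely many distinct points of $J$ have distinct
representatives for $\cal U$-almost all $F$. For $y\in Y$ put
$$
(Ay)(j)=\lim_{\cal U}(A_Fy)(j_F).
$$
By symmetry, every restriction of $Ay$ to a finite set has norm at most
$C\|y\|$. By (\ref{norm}) and monotone convergence, $Ay\in X(J)$ and
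$\|Ay\|\le C\|y\|$. For a finitely supported vector $x$ on $J$ put
$$
Bx=\mbox{weak-}\lim_{\cal U}B_F\Bigl(\sum_jx(j)e_{j_F}\Bigr).
$$
The limit exists and lies in $Y$ by reflexivity. The map $B$ extends to
an operator from $X(J)$ to $Y$ of norm at most $C$.

Fix $y\in Y$ and $\delta>0$. Let $E$ be the finite set
$\{j:|(Ay)(j)|\ge\delta\}$, and put
$$
r_F=A_Fy-\sum_{j\in E}(Ay)(j)e_{j_F}.
$$
For almost all $F$ we have $\|r_F\|\le2C\|y\|$ and
$\|r_F\|_\infty\le2\delta$. Indeed, if the second inequality failed, we
could choose points $i_F$ with $|r_F(i_F)|>2\delta$ for almost all $F$.
But $\lim_{\cal U}r_F(i_F)$ is zero if the point $i=(i_F)$ belongs to
$E$, and equals $(Ay)(i)$ otherwise. Both cases are impossible.

The vector $y-B(1_EAy)$ is the weak limit of $B_Fr_F$. By (\ref{flat2}),
for every $l$,
$$
|y-B(1_EAy)|\le\lim_{\cal U}|r_F|
\le\max\{2^{1-l/2}C\|y\|,\ 2\delta/\la_l\}.
$$
Letting first $\delta\to0$ and then $l\to\infty$, we get $BAy=y$.

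Every vector of $X(J)$ has countable support, and the density of $Y$ is
at most the cardinality of $I$. So $A(Y)$ is supported on a subset of $J$
of at most this cardinality. Restrict $A$ and $B$ to that subset and
identify it with a subset of $I$.
\end{proof}

\section{Subspaces of uncountable density}

We can now prove the main result.

\begin{thm}\label{main}
Let $\kappa$ be a cardinal of uncountable cofinality. The space
$X(\kappa)$ is reflexive, has a $1$-symmetric basis, and is not
isomorphic to a Hilbert space. Every subspace of $X(\kappa)$ of density
$\kappa$ is isomorphic to $X(\kappa)$.
\end{thm}

Only the last assertion remains to be proved. To use the decomposition
method we need a complemented copy of $X(\kappa)$ in each large subspace.
The argument is of a kind familiar from the study of uncountable
symmetric bases (cf.\ [T]). It starts with an upper estimate for disjoint
vectors.

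\begin{lemma}\label{disjoint}
If $(y_\alpha)$ are disjointly supported vectors of norm one in $X(I)$,
then $\|\sum_\alpha c(\alpha)y_\alpha\|\lesssim\|c\|$ for every finitely
supported $c$.
\end{lemma}

\begin{proof}
Let $x=\sum c(\alpha)y_\alpha$. Clearly $|x|\le|c|$. Fix $l\ge1$ and write
$y_\alpha=u_\alpha+v_\alpha$, with both terms supported in the support of
$y_\alpha$ and
$$
|u_\alpha|+\la_{l-1}\|v_\alpha\|_1\le2K_{l-1}(y_\alpha)\le2 .
$$
Then $|v_\alpha|\le3$. For any decomposition $c=u+v$ we have
$$
x=\sum c(\alpha)u_\alpha+\sum u(\alpha)v_\alpha+\sum v(\alpha)v_\alpha .
$$
Estimate the first two sums in $l_2$ and the third in $l_1$. Since
$\la_l\le\la_{l-1}^2$, this gives
$$
K_l(x)\le2\Bigl(\sum_\alpha c(\alpha)^2K_{l-1}(y_\alpha)^2\Bigr)^{1/2}
+3K_{l-1}(c).
$$
Square, multiply by $2^l$ and sum over $l$.
\end{proof}

The assumption on the cofinality enters in the next lemma.

\begin{lemma}\label{copy}
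Let $\kappa$ have uncountable cofinality. Every subspace
$Y\subset X(\kappa)$ of density $\kappa$ contains a complemented copy of
$X(\kappa)$.
\end{lemma}

\begin{proof}
Let $S\subset\kappa$ have cardinality less than $\kappa$. Some nonzero
vector of $Y$ vanishes on $S$. Otherwise, by reflexivity, the coordinate
functionals indexed by $S$ would span a dense subspace of $Y^*$, and $Y$
would have density less than $\kappa$. Supports are countable, so
transfinite induction produces disjointly supported vectors
$y_\alpha\in Y$, $\alpha<\kappa$, of norm one.

Since the cofinality of $\kappa$ is uncountable, we may pass to a
subfamily of the same cardinality and assume that
$|y_\alpha(i_\alpha)|\ge\delta$ for some points $i_\alpha$ and one
$\delta>0$. By Lemma~\ref{disjoint}, $Uc=\sum c(\alpha)y_\alpha$ defines
a bounded operator from $X(\kappa)$ to $Y$. The operator
$Vy=(y(i_\alpha)/y_\alpha(i_\alpha))_\alpha$ from $Y$ to $X(\kappa)$ has
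norm at most $1/\delta$, and $VU$ is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X=X(\kappa)$, and let $Y\subset X$ have density $\kappa$. By
symmetry, $X\simeq X\oplus X$. By Lemma~\ref{copy}, $Y\simeq X\oplus Y_0$
for some $Y_0$. Hence $Y\simeq X\oplus Y$.

In $X(\kappa\times\mathbb N)$, which is isometric to $X$, place a copy of
$Y$ on each set $\kappa\times\{n\}$. Let $\widetilde Y$ be the closed
span of these copies. Splitting off the first copy and shifting the
others shows that $\widetilde Y\simeq Y\oplus\widetilde Y$. By
Theorem~\ref{retract}, $X\simeq\widetilde Y\oplus X_0$ for some $X_0$.
Therefore
$$
X\simeq\widetilde Y\oplus X_0\simeq Y\oplus\widetilde Y\oplus X_0
\simeq Y\oplus X\simeq Y.\qedhere
$$
\end{proof}

\section{Corollaries and countable cofinality}

A reflexive space has the same density as its dual. So
Theorem~\ref{main} also answers the corresponding question for quotients.

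\begin{cor}
If $\kappa$ has uncountable cofinality, the non-Hilbertian space
$X(\kappa)^*$ is isomorphic to each of its quotients of density $\kappa$.
\end{cor}

A subspace of $X(I)$ of infinite density $\nu$ is supported on a set of
cardinality $\nu$. Thus Theorem~\ref{main} classifies all subspaces whose
density has uncountable cofinality. For instance:

\begin{cor}
For $1\le n<\omega$, the space $X(\aleph_n)$ has exactly $n$ nonseparable
subspaces up to isomorphism, namely $X(\aleph_1),\ldots,X(\aleph_n)$.
\end{cor}

We turn to countable cofinality, where the construction of Komorowski and
Tomczak-Jaegermann regains its force. Recall that $\lust(E)$ is the
infimum of the constants $C$ such that the inclusion of each
finite-dimensional subspace into $E$ factors through a space with a
$1$-unconditional basis, with product of norms at most $C$. The space $E$
has \emph{local unconditional structure} if this number is finite. Let
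$\Rad(E)$ be the closed span in $L_2([0,1];E)$ of the functions $r_lx$,
where $r_l$ are the Rademacher functions and $x\in E$. Let $\Rad_n(E)$ be
the part with $l\le n$. We use the following published results.
\begin{description}
\item[(a)] An $\aleph_0$-homogeneous space with an unconditional basis is
Hilbertian, and $l_1$ has a subspace without local unconditional
structure [K-T.1].
\item[(b)] If $E$ is not Hilbertian, then $\Rad(E)$ has a subspace
without local unconditional structure [K-T.2].
\item[(c)] The numbers $\lust(F)$ are unbounded as $F$ runs over all
finite-dimensional spaces [G-L]. Every finite-dimensional space embeds
almost isometrically into any space without finite cotype [M-P].
\item[(d)] In a Banach lattice of finite cotype, the quadratic mean of
$\|\sum\pm y_l\|$ over all signs is equivalent to
$\|(\sum y_l^2)^{1/2}\|$, with constants depending only on the lattice
([L-T], 1.d.6 and Section 1.f).
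\end{description}

\begin{thm}\label{countable}
Let $\kappa$ be an infinite cardinal of countable cofinality. Every
$\kappa$-homogeneous space $E$ with a symmetric basis is isomorphic to a
Hilbert space.
\end{thm}

\begin{proof}
By (a) we may assume that $\kappa$ is uncountable. Renorm $E$ so that its
basis $(e_\gamma)_{\gamma<\kappa}$ is $1$-symmetric.

First, $\lust(F)$ is bounded over the finite-dimensional subspaces
$F\subset E$. Otherwise, by perturbation and symmetry, there are
subspaces $F_n$ with disjoint finite supports and $\lust(F_n)\to\infty$.
Together with the unused basis vectors they span a subspace of density
$\kappa$ in which every $F_n$ is $1$-complemented. This subspace has no
local unconditional structure, so it is not isomorphic to $E$.

It follows that every subspace of $E$ has local unconditional structure.
By (c), $E$ has finite cotype. By (a), its basis is not equivalent to
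that of $l_1(\kappa)$. Symmetry now implies that every functional on $E$
is nonzero on only countably many basis vectors.

Write $\kappa$ as a disjoint union of infinite sets $\Gamma_m$, $m\ge1$,
each of cardinality less than $\kappa$. Partition $\Gamma_m$ into cells
of size $2^m$. Let $Y$ be the closed span of the indicators of all the
cells, and let $Y_n$ be its part supported on $\bigcup_{m>n}\Gamma_m$. By
homogeneity there is an isomorphism $T:E\to Y$.

Fix $n$. The functionals $x\mapsto(Tx)(\gamma)$, with
$\gamma\in\Gamma_1\cup\cdots\cup\Gamma_n$, are all supported on one set
of cardinality less than $\kappa$. The basis vectors outside that set
span an isometric copy of $E$, which $T$ maps into $Y_n$. Hence $E$
embeds into $Y_n$ with a constant independent of $n$.

Identify each cell in $\Gamma_m$ with $\{-1,1\}^m$. For $l\le n$, let
$\rho_l$ be the function on $\bigcup_{m>n}\Gamma_m$ which is the $l$-th
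coordinate on every cell. If $y_1,\ldots,y_n\in Y_n$, then each vector
$\sum\pm\rho_ly_l$ is a rearrangement of $\sum\rho_ly_l$. Applying (d)
twice, we see that the three quantities
$$
\Bigl\|\sum_{l\le n}\rho_ly_l\Bigr\|,\qquad
\Bigl\|\Bigl(\sum_{l\le n}y_l^2\Bigr)^{1/2}\Bigr\|,\qquad
\Bigl\|\sum_{l\le n}r_ly_l\Bigr\|_{\Rad(E)}
$$
are equivalent, with constants independent of $n$. So the spaces
$\Rad_n(Y_n)$, and therefore the spaces $\Rad_n(E)$, embed uniformly into
$E$.

By perturbation, $\lust(F)$ is bounded over all finite-dimensional
subspaces $F\subset\Rad(E)$. Thus every subspace of $\Rad(E)$ has local
unconditional structure, and $E$ is Hilbertian by (b).
\end{proof}

Theorems \ref{main} and \ref{countable} together give a complete answer
for symmetric bases.

\begin{cor}
Let $\kappa$ be an infinite cardinal. A non-Hilbertian
$\kappa$-homogeneous space with a symmetric basis exists if and only if
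$\kappa$ has uncountable cofinality.
\end{cor}

\rem
The isomorphism constants in Theorem~\ref{main} cannot be bounded
independently of the subspace. If they were, $X(\kappa)$ would be
uniformly isomorphic to the spans of the indicators of partitions of
$\kappa$ into cells of size $2^n$. The first part and the last two
paragraphs of the proof of Theorem~\ref{countable} would then show that
$X(\kappa)$ is Hilbertian.

\end{document}
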